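# A linear bound for the dimension of derived categories in terms of embedding dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aihara and Takahashi proved that the bounded derived category of a complete local ring containing a field, with perfect residue field, has finite Rouquier dimension. Aoki extended this to all quasi-excellent rings of finite Krull dimension. We prove a uniform bound. If $R$ is any quotient of an excellent regular ring of dimension $n\ge1$, then $\dim \mathsf D^b(\operatorname{mod}R)\le 12n-1$. For a complete local ring of any characteristic that is not a field, one may take $n$ to be the embedding dimension. Linear growth in $n$ is best possible.

## 1. Introduction

Let $R$ be a commutative Noetherian ring. Write $\mathsf D^b(R)$ for the bounded derived category of finitely generated $R$-modules, and $\mathsf D_{sg}(R)$ for its quotient by the perfect complexes. For an object $G$ of a triangulated category, $\langle G\rangle_m$ consists of the objects built from $G$ using shifts, finite sums, summands and at most $m-1$ cones. The *dimension* of the category is the least $d$ such that it equals $\langle G\rangle_{d+1}$ for some $G$ [Ro].

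### Previous results

*Finiteness.* Rouquier [Ro] proved that $\dim\mathsf D^b(R)<\infty$ when $R$ is of finite type over a perfect field. The main theorem of Aihara and Takahashi [AT] covers localizations of such rings, and complete local rings containing a field with perfect residue field. It provides a generator of the form $\bigoplus R/\mathfrak p_i$.

After work of Iyengar–Takahashi [IT] and Neeman [Ne], Aoki [Ao] proved finiteness for all quasi-excellent rings of finite Krull dimension. Dey, Lank and Takahashi [DLT] proved a counterpart for module categories.

*Upper bounds.* The known general bounds grow with the complexity of the equations defining $R$.

- If $R$ is Artinian, then $\dim\mathsf D^b(R)$ is less than the Loewy length $\ell\ell(R)$ [Ro].
- For isolated hypersurface singularities, Ballard, Favero and Katzarkov [BFK] bound $\dim\mathsf D_{sg}(R)$ using the Loewy length of the Tjurina algebra.
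- Extending Dao–Takahashi [DT], Liu [Li] proved $\dim\mathsf D_{sg}(R)<(\mu(J)-\operatorname{depth}R+1)\,\ell\ell(R/J)$ for equicharacteristic excellent isolated singularities. Here $J$ is an $\mathfrak m$-primary ideal annihilating $\mathsf D_{sg}(R)$, and $\mu(J)$ is its number of generators. Dey and Mifune [DM] extended this to non-isolated singularities.

Bounds in terms of Krull dimension are known under strong hypotheses, for instance for regular rings and for certain rational singularities [Ha].

*Lower bounds.* Mifune [Mi] proved $\dim\mathsf D^b(R)\ge\dim R$ for every $R$. Bergh, Iyengar, Krause and Oppermann [BIKO, Corollary 5.10] proved $\dim \mathsf D_{sg}(R)\ge\operatorname{codim}R-1$ for complete local complete intersections.

### New results

We give a bound that depends only on the number of variables.

**Theorem A.** *Let $S$ be an excellent regular ring of Krull dimension at most $n$, where $n\ge1$. Let $R=S/I$ be any nonzero quotient.*

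1. *There is $G\in\mathsf D^b(R)$ with $\operatorname{mod}R\subseteq\langle G\rangle_{6n}$ and $\mathsf D^b(R)=\langle G\rangle_{12n}$. In particular,*
$$\dim\mathsf D^b(R)\le 12n-1.$$
2. *One has $\dim\mathsf D_{sg}(R)\le 4n+2\operatorname{pd}_SR-1\le 6n-1$.*
3. *There is $H\in\operatorname{mod}R$ with the following property. The $6n$-th syzygy of every finitely generated $R$-module is a summand of a module having a filtration of length $6n$ with subquotients in $\operatorname{add}H$.*

**Corollary B.** *Let $R$ be a local ring of embedding dimension $n\geq 1$ that is a quotient of an excellent regular ring. For example, $R$ may be complete, or essentially of finite type over a field or over $\mathbb Z$. Then*
$$\dim\mathsf D^b(R)\le12n-1,\qquad \dim\mathsf D_{sg}(R)\le 6n-2\operatorname{depth}R-1 .$$
*If $R$ is a complete local complete intersection, then $(n-1)/2\le\dim\mathsf D^b(R)\le 12n-1$.*

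For example, every quotient of $k[[x,y]]$ has $\dim\mathsf D^b\le23$. Every complete hypersurface in $n$ variables has $\dim\mathsf D_{sg}\le4n+1$. To my knowledge, no bound depending only on embedding dimension was known, even for Artinian rings or for hypersurfaces.

An Artinian complete intersection of embedding dimension $n$ has $\dim\mathsf D^b\ge\dim \mathsf D_{sg}\ge n-1$. So the linear order is optimal, and embedding dimension cannot be replaced by Krull dimension. The constants have not been optimized.

Theorem A applies to every ring in the main theorem of [AT]. It recovers that theorem on taking prime filtrations of the homology of $G$. We make no claim about quasi-excellent rings that are not quotients of excellent regular rings.

### Method

Complexes pushed forward from a resolution of $\operatorname{Spec}R$ cannot give a uniform bound. Already for a reduced plane curve, the number of steps needed to build $R$ from them is the multiplicity [Di]. We instead alter the ambient scheme $\operatorname{Spec}S$ so that $I$ becomes a monomial, and we keep the derived pullback of $R$.

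On the alteration we construct a sheaf of dg algebras. On regular charts, the modules we need over it have resolutions whose length is independent of the exponents of the monomial (§§3–4). Sections 5 and 6 globalize this at an additive cost.

The use of Gabber's uniformization theorem for generation is due to Aoki [Ao], following Neeman's use of alterations [Ne]. Derived pullback to a blowup was suggested by the Briançon–Skoda theorem of [MMRS]. The algebra in §3 is a several-variable version of Auslander's construction [Au]; compare [DFI] for reduced normal crossings. The last step adapts Rouquier's argument [Ro] of truncating a resolution and splitting off the remainder.

## 2. Preliminaries

Complexes are graded homologically, with $X[1]_i=X_{i-1}$ and $H^q=H_{-q}$. We use the subcomplex and the quotient complex
$$\tau_{\ge0}X=(\cdots\to X_1\to Z_0X),\qquad \tau_{\le p}X=(X_p/B_pX\to X_{p-1}\to\cdots).$$
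Modules are right modules. For a sheaf of dg rings $\mathcal E$, we write $\mathsf D(\mathcal E)$ for the derived category of sheaves of dg $\mathcal E$-modules; see [St].

The class $\mathcal X*\mathcal Y$ consists of the objects $Z$ in triangles $X\to Z\to Y\to X[1]$ with $X\in\mathcal X$ and $Y\in\mathcal Y$. This operation is associative. Write $\operatorname{add}G$ for the summands of finite sums of copies of $G$, and put
$$G^{[u,v]}=\operatorname{add}(G[u])*\operatorname{add}(G[u+1])*\cdots*\operatorname{add}(G[v])\ \subseteq\ \langle G\rangle_{v-u+1}.$$

An *alteration* is a projective, surjective, generically finite morphism of integral Noetherian schemes. We use two deep theorems.

**Theorem 2.1 (Gabber).** *Let $Y$ be an integral, separated, quasi-excellent Noetherian scheme, and let $Z\subsetneq Y$ be closed. There are an alteration $Y'\to Y$, a finite open cover $Y'=\bigcup V_\alpha$, and factorizations $V_\alpha\to X_\alpha\to Y$ such that:*

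- *$X_\alpha$ is regular and integral;*
- *$X_\alpha\to Y$ is of finite type, dominant and generically finite;*
- *the preimage of $Z$ in $X_\alpha$ is the support of a strict normal crossings divisor, possibly empty.*

This is [ILO, Exposé VII, Théorème 1.1] combined with the standard form of coverings in [ILO, Exposé II, Théorème 3.2.1]. Chow's lemma makes $Y'\to Y$ projective.

**Theorem 2.2 (the derived direct summand theorem, Bhatt [Bh]).** *If $S$ is a regular Noetherian ring and $Y\to\operatorname{Spec}S$ is proper and surjective, then $S\to R\Gamma(Y,\mathcal O_Y)$ is a split monomorphism in $\mathsf D(S)$.*

Our results will follow from this statement.

**Theorem 2.3.** *Let $S$ be an excellent regular domain of dimension at most $n$. Let $R=S/I$ with $0\ne I\ne S$, and let $p\ge\operatorname{pd}_SR$ be an integer. There is $G\in\mathsf D^b(R)$, with $H_iG=0$ for $i>p$, such that every $M\in\operatorname{mod}R$ with $\operatorname{pd}_SM\le p$ is a summand of an object of $G^{[1-n,\;3n+2p]}$. In particular, every such $M$ lies in $\langle G\rangle_{4n+2p}$.*

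Until this theorem is proved, fix $S,I,R,n,p$ as in its statement. Note that $n,p\ge1$. Put
$$g=2n+2p.$$

An integral scheme that is of finite type, dominant and generically finite over $S$ has dimension at most $n$, by the dimension inequality. The fibres of an alteration $Y\to\operatorname{Spec}S$ therefore have dimension at most $n-1$. The theorem on formal functions gives
$$H^s(Y,\mathcal M)=0\quad\text{for } s\ge n\text{ and }\mathcal M\text{ coherent}.\tag{2.1}$$

## 3. Modules over a monomial hypersurface

Let $T$ be a regular local ring with regular system of parameters $x_1,\dots,x_m$, where $m\le n$. Fix $a\in\mathbb N^m$, and order exponents componentwise. Put
$$U=\bigoplus_{0\le b\le a}T/(x^b),\qquad A=\operatorname{End}_T(U).$$
For a finitely generated $T/(x^a)$-module $X$, set
$$\delta(X)=\operatorname{pd}_A\operatorname{Hom}_T(U,X),$$
with $\delta(0)=0$.

The module $U$ has $T/(x^a)$ as a summand, and each nonzero $T/(x^b)$ has a local endomorphism ring. Hence $\delta(X)=0$ exactly when $X$ is a finite sum of modules $T/(x^b)$ with $b\le a$.

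Call a short exact sequence $0\to X'\to X''\to X\to0$ of such modules *$U$-exact* if $\operatorname{Hom}_T(U,-)$ keeps it exact. In that case
$$\delta(X')\le\max\{\delta(X''),\ \delta(X)-1\}.\tag{3.1}$$

**Lemma 3.1.**

1. *Every finitely generated $T/(x^a)$-module $X$ has $\delta(X)\le2n$.*
2. *For $0\le b,c\le a$, one has $\delta(T/(x^b,x^c))\le1$.*

*Proof.* (1) Let $\Lambda$ be the ring of matrices over $T$, indexed by the exponents $0\le b\le a$, whose $(b,c)$ entry lies in
$$(x^b):x^c=(x^{\max(b-c,0)}).$$
Let $e_b$ be the diagonal idempotents, and let $P_b=e_b\Lambda$ be the $b$-th row. Then $\Lambda=\Lambda_1\otimes_T\cdots\otimes_T\Lambda_m$, where $\Lambda_i$ is formed in the same way from $x_i$ and $a_i$ alone.

Consider one factor and drop the index $i$. Regard all rows as submodules of $T^{a+1}$.

- If $b>0$, then $xP_{b-1}$ agrees with $P_b$ in the columns $c<b$, and with $xP_b$ in the columns $c\ge b$.
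- If $b<a$, then $P_{b+1}$ agrees with $xP_b$ in the columns $c\le b$, and with $P_b$ in the columns $c>b$.

Let $P_b'\subset P_b$ be obtained by replacing $T$ with $xT$ in column $b$. For $0<b<a$ we get an exact sequence
$$0\to xP_b\to xP_{b-1}\oplus P_{b+1}\to P'_b\to0 .$$
In the other cases $P_b'$ is projective: it is $P_1$ if $b=0<a$, it is $xP_{a-1}$ if $b=a>0$, and it is $xP_0$ if $a=0$. So $P_b/P_b'$, which is $T/(x)$ as a $T$-module, has a projective resolution of length at most $2$.

Tensor these resolutions over $T$ for $i=1,\dots,m$. Since $x_1,\dots,x_m$ is a regular sequence, we obtain a projective $\Lambda$-resolution of length at most $2m$. It resolves a quotient of $P_b$ whose underlying $T$-module is the residue field.

These quotients are all the simple $\Lambda$-modules, since each $e_b\Lambda e_b=T$ is local. The global dimension of a module-finite algebra over a Noetherian local ring is the maximum of the projective dimensions of its simple modules. Thus $\operatorname{gldim}\Lambda\le2m$.

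Now $\operatorname{Hom}_T(T/(x^c),T/(x^b))=((x^b):x^c)/(x^b)$. Hence $A=\Lambda/\mathfrak J$, where $\mathfrak J$ has $(b,c)$ entry $(x^b)$. Comparing entries shows that multiplication gives an isomorphism $\Lambda e_0\otimes_Te_0\Lambda\cong\mathfrak J$.

Let $P$ be a projective $\Lambda$-resolution of an $A$-module, of length at most $2m$. Then $Pe_0$ is acyclic and $e_0\Lambda$ is $T$-free. So $P\mathfrak J\cong Pe_0\otimes_Te_0\Lambda$ is acyclic, and $P/P\mathfrak J$ is a projective $A$-resolution of the same module. This proves (1).

(2) Consider the exact sequence
$$0\to T/(x^{\max(b,c)})\to T/(x^b)\oplus T/(x^c)\to T/(x^b,x^c)\to0.$$
It is $U$-exact by the usual rule $(x^b,x^c):x^d=((x^b):x^d)+((x^c):x^d)$. This rule holds in $T$: cancel one variable at a time, using that each $T/(x_i)$ is factorial. ∎

## 4. A sheaf of dg algebras

Apply $\tau_{\le p}$ to a Tate resolution of $R$ over $S$. This gives a dg $S$-algebra $K$ and a quasi-isomorphism $K\to R$. Here $K_0=S$, and $K$ consists of finitely generated projective $S$-modules in degrees $0,\dots,p$. We identify $\mathsf D(K)$ with $\mathsf D(R)$.

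Let $M\in\operatorname{mod}R$ have $\operatorname{pd}_SM\le p$. Apply $\tau_{\le p}$ to a degreewise finite semifree $K$-resolution of $M$. This gives a dg $K$-module $F\simeq M$ consisting of finitely generated projective $S$-modules in degrees $0,\dots,p$.

### The construction

A *marked scheme* is an integral Noetherian scheme $Y$ dominating $\operatorname{Spec}S$, together with a finite family $(J_\lambda)_{\lambda\in L}$ of invertible ideals containing $I\mathcal O_Y$. Repetitions are allowed. A *morphism* $(Y',J')\to(Y,J)$ is an $S$-morphism $\rho$ together with an inclusion $L\subseteq L'$ such that $J'_\lambda=J_\lambda\mathcal O_{Y'}$ for $\lambda\in L$. The natural map $\rho^*J_\lambda\to J'_\lambda$ is then an isomorphism.

For a marked scheme $Y$, place the complex $(J_\lambda\to\mathcal O_Y)$ in degrees $1$ and $0$, and put
$$\mathcal Q_Y=\mathcal O_Y\oplus\bigoplus_{\lambda\in L}\bigoplus_{i=0}^p(J_\lambda\to\mathcal O_Y)[i],$$
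$$\mathcal B_Y=\mathcal O_Y\otimes_SK,\qquad \mathcal G_Y=\tau_{\le p}(\mathcal Q_Y\otimes_SK).$$
For a dg $\mathcal B_Y$-module $N$ with $N_i=0$ for $i>p$, define
$$h(N)=\tau_{\ge0}\mathcal Hom_{\mathcal B_Y}(\mathcal G_Y,N)=\tau_{\ge0}\mathcal Hom_{\mathcal O_Y}(\mathcal Q_Y,N).\tag{4.1}$$
These Hom complexes are not derived. For the second equality, note that a map $\mathcal Q_Y\otimes_SK\to N$ factors through $\tau_{\le p}$ if it has positive degree or is a chain map of degree zero. Since $\mathcal Q_Y$ is a bounded complex of vector bundles, $h$ preserves quasi-isomorphisms.

Set
$$\mathcal E_Y=h(\mathcal G_Y),\qquad\mathcal F_Y=h(\mathcal O_Y\otimes_SF).$$
Composition makes $\mathcal E_Y$ a dg $\mathcal O_Y$-algebra and each $h(N)$ a dg $\mathcal E_Y$-module. Both $\mathcal E_Y$ and $\mathcal F_Y$ are bounded complexes of coherent sheaves in nonnegative degrees. Their formation commutes with localization. **The algebra $\mathcal E_Y$ does not depend on $M$.**

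Let $e$ be the idempotent of $\mathcal E_Y$ projecting onto the summand $\mathcal B_Y$ of $\mathcal G_Y$. Then
$$e\mathcal E_Ye=\mathcal B_Y,\qquad\mathcal E_Ye=\mathcal G_Y,\qquad\mathcal F_Ye=\mathcal O_Y\otimes_SF.\tag{4.2}$$

Let $\rho:Y'\to Y$ be a morphism of marked schemes. Ordinary pullback commutes with $\tau_{\le p}$, so $\rho^*\mathcal G_Y$ is canonically a summand of $\mathcal G_{Y'}$. Let $e_\rho$ be the projection onto it. Pulling back homomorphisms gives a map of dg rings and a compatible map of modules,
$$\rho^{-1}\mathcal E_Y\to e_\rho\mathcal E_{Y'}e_\rho,\qquad\rho^{-1}\mathcal F_Y\to\mathcal F_{Y'}e_\rho.\tag{4.3}$$
These maps are compatible with composition of morphisms.

### The local bound

Call a marked scheme $\operatorname{Spec}T$ *monomial* if $T$ is regular local of dimension at most $n$ and the following hold.

- (a) $IT=(x^a)$ for a regular system of parameters $x$.
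- (b) Every ideal $(x^b)$ with $0\le b\le a$ occurs in the marking.
- (c) All ideals of minors of the differentials of $T\otimes_SK$ are principal.

By unique factorization, every ideal in the marking is then one of the $(x^b)$.

**Proposition 4.1.** *If $\operatorname{Spec}T$ is monomial, then $\mathcal F_T\in\mathcal E_T^{[0,g]}$ in $\mathsf D(\mathcal E_T)$.*

*Proof.* Put $B=T\otimes_SK$. The homology of any dg $B$-module is a module over $H_0B=T/(x^a)$. We prove that $h(N)\in\mathcal E_T^{[0,g]}$ for every dg $B$-module $N$ that is finite over $T$ and concentrated in degrees $0,\dots,p$.

Write $\operatorname{Kos}(t)$ for the complex $T\xrightarrow{t}T$ in degrees $1$ and $0$. For $0\le b\le a$ and $0\le i\le p$, condition (b) shows that $\mathcal G_T$ has the summand
$$\mathcal G_{b,i}=\tau_{\le p}(\operatorname{Kos}(x^b)[i]\otimes_TB).$$

**Step 1: the homology of $\mathcal G_{b,i}$.** We claim that
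$$H_j\mathcal G_{b,i}=0\ \ (j<i),\qquad H_i\mathcal G_{b,i}=T/(x^b),\qquad\delta(H_j\mathcal G_{b,i})\le1\ \ (\text{all }j).\tag{4.4}$$
The first two assertions are immediate.

A matrix over a local domain whose ideals of minors are all principal can be diagonalized. Indeed, some entry generates the ideal of entries. If it is nonzero, factor it out, clear its row and column, and use induction.

By (c), the cycles $Z_jB$ therefore have complements $C_j$ in $B_j$. Each map $C_j\to Z_{j-1}B$ can be diagonalized too. It is an isomorphism over the fraction field, since $x^a$ kills $H(B)$. Thus, as a $T$-complex, $B$ is a sum of shifts of complexes $\operatorname{Kos}(t)$. Each such $t$ divides $x^a$, so we may take $t=x^c$ with $c\le a$.

The complex $\operatorname{Kos}(x^b)\otimes_T\operatorname{Kos}(x^c)$ has $H_0=T/(x^b,x^c)$, $H_1\cong T/(x^{\min(b,c)})$ and $H_2=0$. Lemma 3.1(2) now gives (4.4).

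**Step 2: one step of a resolution.** For each $i$, choose a map $U_i\to H_iN$ that is surjective on $\operatorname{Hom}_T(U,-)$, with $U_i$ a finite sum of modules $T/(x^b)$. When $\delta(H_iN)=0$, choose an isomorphism.

There are natural exact sequences
$$0\to\frac{H_{i+1}N}{x^bH_{i+1}N}\to H_0\operatorname{Hom}_T(\operatorname{Kos}(x^b)[i],N)\to\operatorname{Hom}_T(T/(x^b),H_iN)\to0.\tag{4.5}$$
By (4.1) and (4.5), every map $T/(x^b)\to H_iN$ is induced by a dg $B$-module map $\mathcal G_{b,i}\to N$. Lift the maps on all summands of all the $U_i$. This gives $u:W\to N$, where $W$ is a finite sum of modules $\mathcal G_{b,i}$.

Each $H_j(u)$ is surjective on $\operatorname{Hom}_T(U,-)$, and in particular is surjective. So $u$ induces surjections on both outer terms of (4.5). It follows that $H_0(h(u))$ is surjective.

Put $N'=\tau_{\ge0}(\operatorname{cone}(u)[-1])$. This dg module is again finite over $T$ and concentrated in degrees $0,\dots,p$. It is quasi-isomorphic to $\operatorname{cone}(u)[-1]$, and there are $U$-exact sequences
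$$0\to H_jN'\to H_jW\to H_jN\to0.\tag{4.6}$$
Moreover,
$$h(N')\simeq h(\operatorname{cone}(u)[-1])=\tau_{\ge0}(\operatorname{cone}(h(u))[-1])\simeq\operatorname{cone}(h(u))[-1].$$
The equality follows by comparing terms, and the last quasi-isomorphism uses the surjectivity of $H_0(h(u))$. We obtain a triangle
$$h(W)\to h(N)\to h(N')[1]\to h(W)[1],\qquad h(W)\in\operatorname{add}\mathcal E_T.\tag{4.7}$$

**Step 3: termination.** Iterate $N\mapsto N'$. By (3.1), (4.4) and (4.6),
$$\delta(H_jN')\le\max\{1,\ \delta(H_jN)-1\}.$$
By Lemma 3.1(1), all homology modules have $\delta\le1$ after $2n-1$ steps. This remains true at all later steps.

Suppose that, in addition, $H_jN=0$ for $j<i$. Then $H_jW=0$ for $j<i$, and $H_iW=U_i$. So $H_jN'=0$ for $j<i$, and $\delta(H_iN')=0$ by (3.1). At the next step the chosen map in degree $i$ is an isomorphism, so $H_jN''=0$ for $j\le i$.

Thus two steps remove each of the degrees $0,\dots,p$ in turn. After $(2n-1)+2(p+1)=g+1$ steps in total, the module is acyclic. The triangles (4.7) give $h(N)\in\mathcal E_T^{[0,g]}$. ∎

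## 5. Approximation by finitely many twists

**Proposition 5.1.** *Let $Y\to\operatorname{Spec}S$ be an alteration, with a closed immersion $\iota:Y\to\mathbb P^\ell_S$. Let $\mathcal E$ be a dg $\mathcal O_Y$-algebra that is a bounded complex of coherent sheaves in nonnegative degrees. Fix $v\ge0$.*

*There is a finite sum $\mathcal W$ of twists $\mathcal E(t)$ with the following property. Every $\mathcal F\in\mathsf D(\mathcal E)$ with bounded coherent homology in degrees $\ge0$ fits in a triangle*
$$\mathcal P\to\mathcal F\to\mathcal C\to\mathcal P[1],$$
*where $\mathcal P\in\mathcal W^{[1-n,v]}$ and $\mathcal C$ has bounded coherent homology in degrees $>v$.*

*Proof.* **Step 1: removing the lowest homology.** Put $\mathcal T=\bigoplus_{j=0}^\ell\mathcal O(-j)$ on $\mathbb P^\ell_S$. Beilinson's resolution of the diagonal [Be] has terms $\Omega^j(j)\boxtimes\mathcal O(-j)$. It exhibits $\iota_*\mathcal F$ as an iterated extension of the objects
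$$R\Gamma(Y,\mathcal F\otimes\iota^*\Omega^j(j))\otimes^L_S\mathcal O(-j)[j],\qquad0\le j\le\ell.$$
By (2.1) and the regularity of $S$, each of these is represented by a bounded complex over $\operatorname{add}\mathcal T$ in degrees $\ge1-n$.

Since $\operatorname{Ext}^{>0}(\mathcal T,\mathcal T)=0$, derived morphisms between bounded complexes over $\operatorname{add}\mathcal T$ are represented by chain maps. Taking mapping cones, we represent $\iota_*\mathcal F$ by a bounded complex $\mathcal L$ over $\operatorname{add}\mathcal T$ in degrees $\ge1-n$.

The complex $\mathcal L$ is exact in negative degrees. So for $\mathcal V=Z_0\mathcal L$ the sequence
$$0\to\mathcal V\to\mathcal L_0\to\mathcal L_{-1}\to\cdots\to\mathcal L_{1-n}\to0$$
is exact. Hence $\mathcal V$ is a vector bundle, and $\mathcal V\in\mathcal T^{[1-n,0]}$.

The map $\mathcal V\to\iota_*\mathcal F$ is surjective on $\mathcal H_0$. So is the map $\iota^*\mathcal V\otimes\mathcal E\to\mathcal F$ in $\mathsf D(\mathcal E)$ obtained by adjunction. The source of the latter lies in $(\iota^*\mathcal T\otimes\mathcal E)^{[1-n,0]}$ and has homology in degrees $\ge0$. Its cone therefore has homology in degrees $\ge1$.

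**Step 2: iteration.** By Serre vanishing, choose $\mu>0$ such that
$$H^s(Y,\mathcal H_i(\mathcal E)(t))=0\qquad\text{for all } i,\ s>0,\ t\ge\mu-\ell.$$
Put
$$\mathcal W_r=\bigoplus_{j=0}^\ell\mathcal E(-r\mu-j),\qquad\mathcal W=\bigoplus_{r=0}^v\mathcal W_r.$$
These objects do not depend on $\mathcal F$. For $t\ge\mu-\ell$, the hypercohomology of $\mathcal E(t)$ vanishes in positive cohomological degrees. Hence
$$\operatorname{Hom}_{\mathsf D(\mathcal E)}(\mathcal W_{r'},\mathcal W_r[q])=0\qquad(r'>r,\ q>0).\tag{5.1}$$

Set $\mathcal C^0=\mathcal F$. For $r=0,\dots,v$, apply Step 1 to $\mathcal C^r(r\mu)[-r]$, and then undo the twist and the shift. This gives triangles
$$\mathcal P^r\to\mathcal C^r\to\mathcal C^{r+1}\to\mathcal P^r[1],\qquad\mathcal P^r\in\mathcal W_r^{[r+1-n,\,r]},$$
where $\mathcal C^{r+1}$ has bounded coherent homology in degrees $\ge r+1$.

Put $\mathcal C=\mathcal C^{v+1}$. By the octahedral axiom, the fibre $\mathcal P$ of $\mathcal F\to\mathcal C$ lies in
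$$\mathcal W_0^{[1-n,0]}*\mathcal W_1^{[2-n,1]}*\cdots*\mathcal W_v^{[v+1-n,v]}.$$

**Step 3: reordering.** Expand this product into factors $\operatorname{add}(\mathcal W_r[i])$. If $r<r'$ and $i\ge i'$, then every extension in
$$\operatorname{add}(\mathcal W_r[i])*\operatorname{add}(\mathcal W_{r'}[i'])$$
splits, by (5.1). Two such adjacent factors may therefore be interchanged or merged.

Sort the factors by $i$, interchanging adjacent factors only when $i>i'$. Such a pair is still in its original order, so $r<r'$ and the interchange is allowed. After sorting, the factors with a given $i$ appear with $r$ increasing. They merge into a single factor contained in $\operatorname{add}(\mathcal W[i])$. Hence $\mathcal P\in\mathcal W^{[1-n,v]}$. ∎

## 6. A tower of alterations

Theorem 2.1 supplies regular charts, but the alteration itself may be singular. We compensate by applying the theorem $n+1$ times.

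Let $Y_0$ be the blowup of $\operatorname{Spec}S$ along the product of all nonzero ideals of minors of the differentials of $K$. Give it the empty marking. All these ideals become invertible on $Y_0$. One of them is $I$, the image of $K_1\to K_0$.

**Lemma 6.1.** *Let $Y$ be a marked scheme that is an alteration of $Y_0$. There is a morphism of marked schemes $\rho:Y^+\to Y$, which is an alteration, such that for each $y\in Y^+$ the morphism of marked schemes*
$$\operatorname{Spec}\mathcal O_{Y^+,y}\to\operatorname{Spec}\mathcal O_{Y,\rho(y)}$$
*factors through a monomial marked scheme.*

*Proof.* Apply Theorem 2.1 to $Z=V(I\mathcal O_Y)$. On $X_\alpha$, the ideal $I\mathcal O_{X_\alpha}$ defines an effective Cartier divisor with strict normal crossings support. Only finitely many invertible ideals contain it. Call them $J_{\alpha\beta}$.

Extend each $J_{\alpha\beta}\mathcal O_{V_\alpha}$ to a coherent ideal of $\mathcal O_{Y'}$ containing $I\mathcal O_{Y'}$. Let $Y^+$ be the blowup of $Y'$ along the product of these extensions. Mark $Y^+$ by their inverse image ideals, together with the inverse image of the marking of $Y$.

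A point $y\in Y^+$ lies over some $V_\alpha$. Let $T$ be the local ring of its image in $X_\alpha$. Mark $\operatorname{Spec}T$ by the inverse image of the marking of $Y$ and by the ideals $J_{\alpha\beta}T$ for this $\alpha$. This gives the required factorization.

Conditions (a) and (b) hold by construction. Condition (c) holds because $\operatorname{Spec}T$ maps to $Y_0$. Finally, $\dim T\le\dim X_\alpha\le n$. ∎

Define $Y_{j+1}=Y_j^+$ for $0\le j\le n$. This tower does not depend on $M$. From now on write
$$Y=Y_{n+1},\qquad\mathcal E=\mathcal E_Y,\qquad\mathcal F=\mathcal F_Y.$$
By (4.2), there is an exact functor
$$\Phi:\mathsf D(\mathcal E)\to\mathsf D(K),\qquad\Phi(\mathcal N)=R\Gamma(Y,\mathcal Ne),$$
and a natural map $\eta:F\to R\Gamma(Y,\mathcal O_Y\otimes_SF)=\Phi(\mathcal F)$.

**Proposition 6.2.** *Let $\mathcal C\in\mathsf D(\mathcal E)$ have bounded homology, concentrated in degrees $>g+n$. Then $\Phi(\xi)\circ\eta=0$ for every morphism $\xi:\mathcal F\to\mathcal C$.*

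*Proof.* Let $\pi_j:Y\to Y_j$ be the projections. On the topological space $Y$, put
$$\mathcal E_j=\pi_j^{-1}\mathcal E_{Y_j},\qquad\mathcal F_j=\pi_j^{-1}\mathcal F_{Y_j},\qquad\mathcal C_j=\mathcal Ce_{\pi_j},$$
$$\mathcal R_j=R\mathcal Hom_{\mathcal E_j}(\mathcal F_j,\mathcal C_j).$$
Multiplying by an idempotent and restricting scalars are exact operations. So the maps (4.3) induce morphisms
$$\mathcal R_{n+1}\to\mathcal R_n\to\cdots\to\mathcal R_0$$
in the derived category of abelian sheaves on $Y$. Each $\mathcal R_j$ is cohomologically bounded below.

**Step 1: stalks.** For $y\in Y$ we have
$$\mathcal H^q(\mathcal R_j)_y=\operatorname{Hom}_{\mathsf D(\mathcal E_{j,y})}(\mathcal F_{j,y},\mathcal C_{j,y}[q]).\tag{6.1}$$
Indeed, over an affine open of $Y_j$, the module $\mathcal F_{Y_j}$ has a semifree resolution with generators in nonnegative degrees, finitely many in each degree. Since $\mathcal C_j$ has bounded homology, only finitely many generators affect either side for fixed $q$. For a finite semifree module the formula is clear.

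**Step 2: local vanishing.** We claim that
$$\mathcal H^q(\mathcal R_{j+1})\to\mathcal H^q(\mathcal R_j)\quad\text{is zero for }q\ge-n.\tag{6.2}$$
Fix $y\in Y$. Lemma 6.1 gives a factorization
$$\operatorname{Spec}\mathcal O_{Y_{j+1},\pi_{j+1}(y)}\xrightarrow{\ \sigma\ }\operatorname{Spec}T\to\operatorname{Spec}\mathcal O_{Y_j,\pi_j(y)}$$
with $\operatorname{Spec}T$ monomial. Put $C=\mathcal C_{j+1,y}e_\sigma$. This is a dg $\mathcal E_T$-module with homology in degrees $>g+n$.

By (6.1) and the compatibility of (4.3) with composition, the stalk at $y$ of the map in (6.2) factors through
$$\operatorname{Hom}_{\mathsf D(\mathcal E_T)}(\mathcal F_T,C[q]).$$
For $0\le i\le g$ and $q\ge-n$, we have $\operatorname{Hom}(\mathcal E_T[i],C[q])=H_{i-q}(C)=0$. Proposition 4.1 shows that the displayed group vanishes. This proves (6.2).

**Step 3: global vanishing.** Consider the spectral sequences
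$$H^s(Y,\mathcal H^q(\mathcal R_j))\Longrightarrow\operatorname{Hom}_{\mathsf D(\mathcal E_j)}(\mathcal F_j,\mathcal C_j[s+q]).$$
The space $Y$ is Noetherian of dimension at most $n$, so only $0\le s\le n$ contributes. Thus $\operatorname{Hom}(\mathcal F_j,\mathcal C_j)$ has a natural filtration
$$\mathrm{Fil}^0\supseteq\mathrm{Fil}^1\supseteq\cdots\supseteq\mathrm{Fil}^{n+1}=0,$$
whose $s$-th quotient is a subquotient of $H^s(Y,\mathcal H^{-s}(\mathcal R_j))$.

By (6.2), each transition map sends $\mathrm{Fil}^s$ into $\mathrm{Fil}^{s+1}$. There are $n+1$ transition maps, so $\xi$ maps to zero in $\operatorname{Hom}(\mathcal F_0,\mathcal C_0)$.

The marking of $Y_0$ is empty. Hence $e_{\pi_0}=e$ and $\mathcal F_0=\pi_0^{-1}(\mathcal O_{Y_0}\otimes_SF)$. We have shown that the composite $\mathcal F_0\to\mathcal Fe\to\mathcal Ce$ is zero in the derived category of $\mathcal E_0=\pi_0^{-1}(\mathcal O_{Y_0}\otimes_SK)$. Apply $R\Gamma(Y,-)$, with values in $\mathsf D(K)$, and precompose with $F\to R\Gamma(Y,\mathcal F_0)$. This gives $\Phi(\xi)\circ\eta=0$. ∎

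## 7. Proofs of the main results

**Proof of Theorem 2.3.** Apply Proposition 5.1 to $(Y,\mathcal E)$ with $v=g+n=3n+2p$. Put $G=\Phi(\mathcal W)$. This object does not depend on $M$.

By (4.2), $G$ is a finite sum of complexes $R\Gamma(Y,\mathcal G_Y(t))$. Since $Y$ is projective over $S$, the homology of $G$ is bounded and finitely generated. It vanishes in degrees above $p$. In particular $G\in\mathsf D^b(R)$.

Given $M$, form $F$ and $\mathcal F$ as above. Computing with a Čech complex identifies $\eta$ with
$$\bigl(S\to R\Gamma(Y,\mathcal O_Y)\bigr)\otimes^L_SF .$$
By Theorem 2.2, $\eta$ is a split monomorphism in $\mathsf D(K)$.

Take the triangle $\mathcal P\to\mathcal F\xrightarrow{\xi}\mathcal C\to\mathcal P[1]$ of Proposition 5.1. Proposition 6.2 gives $\Phi(\xi)\circ\eta=0$, so $\eta$ factors through $\Phi(\mathcal P)$. Therefore $M\simeq F$ is a summand of $\Phi(\mathcal P)$, which lies in $G^{[1-n,\,3n+2p]}$. ∎

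**Proof of Theorem A.** A regular ring is a finite product of regular domains, so we may assume that $S$ is a domain. If $I=0$, take $G=H=S$ and use $\operatorname{gldim}S\le n$. So assume $0\ne I\ne S$.

(1) Theorem 2.3 with $p=n$ gives $G$ with $\operatorname{mod}R\subseteq\langle G\rangle_{6n}$. For a bounded complex $X$ of finitely generated modules, the cycles and boundaries give an exact sequence
$$0\to Z(X)\to X\to B(X)[1]\to0.$$
The outer complexes have zero differential, so they lie in $\langle G\rangle_{6n}$. Hence $X\in\langle G\rangle_{12n}$.

(2) Every object of $\mathsf D_{sg}(R)$ is a shift of a module, and that module may be replaced by any of its syzygies. We have
$$\operatorname{pd}_S\Omega_RM\le\max\{\operatorname{pd}_SR,\ \operatorname{pd}_SM-1\}.$$
So a sufficiently high syzygy has projective dimension at most $\operatorname{pd}_SR$ over $S$. Apply Theorem 2.3 with $p=\operatorname{pd}_SR$.

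(3) Take $G$ from Theorem 2.3 with $p=n$, and put $s=6n$. The objects $G[i]$ with $1-n\le i\le5n$ have no homology above degree $s$.

For $X\in\mathsf D^b(R)$ with no homology above degree $s$, choose a resolution $L$ by finitely generated projective $R$-modules. Put $\Omega^sX=\operatorname{coker}(L_{s+1}\to L_s)$. Up to projective summands, this module is independent of $L$ and is compatible with direct sums.

A triangle $X'\to X\to X''\to X'[1]$ of such objects is represented by a degreewise split exact sequence of resolutions, in which the outer two may be prescribed. Since $H_{s+1}X''=0$, it gives an exact sequence
$$0\to\Omega^sX'\to\Omega^sX\to\Omega^sX''\to0.$$
Every finitely generated module is a summand of an object of $G^{[1-n,5n]}$, which has $6n$ factors. So the assertion holds with
$$H=R\oplus\bigoplus_{i=1-n}^{5n}\Omega^s(G[i]).\qquad∎$$

**Proof of Corollary B.** Write $R=S/I$ with $S$ excellent and regular. For complete $R$, this is possible by Cohen's structure theorem. After localizing, we may assume that $(S,\mathfrak n)$ is local. After successively factoring out elements of $I\setminus\mathfrak n^2$, we may assume that $I\subseteq\mathfrak n^2$.

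Then $\dim S=n$, and $\operatorname{pd}_SR=n-\operatorname{depth}R$ by the Auslander–Buchsbaum formula. Theorem A gives both upper bounds.

For a complete local complete intersection, [Mi] and [BIKO] give
$$\dim\mathsf D^b(R)\ge\max\{\dim R,\ n-\dim R-1\}\ge(n-1)/2.\qquad∎$$

## References

- [AT] T. Aihara, R. Takahashi, *Generators and dimensions of derived categories*, arXiv:1106.0205.
- [Ao] K. Aoki, *Quasiexcellence implies strong generation*, J. Reine Angew. Math. 780 (2021), 133–138.
- [Au] M. Auslander, *Representation dimension of Artin algebras*, Queen Mary College Mathematics Notes, 1971.
- [BFK] M. Ballard, D. Favero, L. Katzarkov, *Orlov spectra: bounds and gaps*, Invent. Math. 189 (2012).
- [Be] A. Beilinson, *Coherent sheaves on $\mathbb P^n$ and problems of linear algebra*, Funct. Anal. Appl. 12 (1978).
- [BIKO] P. A. Bergh, S. B. Iyengar, H. Krause, S. Oppermann, *Dimensions of triangulated categories via Koszul objects*, Math. Z. 265 (2010).
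- [Bh] B. Bhatt, *On the direct summand conjecture and its derived variant*, Invent. Math. 212 (2018).
- [DFI] H. Dao, E. Faber, C. Ingalls, *Noncommutative (crepant) desingularizations and the global spectrum of commutative rings*, arXiv:1401.3000.
- [DT] H. Dao, R. Takahashi, *Upper bounds for dimensions of singularity categories*, arXiv:1203.1683.
- [DLT] S. Dey, P. Lank, R. Takahashi, *Strong generation for module categories*, arXiv:2307.13675.
- [DM] S. Dey, Y. Mifune, *Upper bounds for dimensions of singularity categories and their annihilators*, arXiv:2408.12206.
- [Di] S. Diembeck, *Birational derived splinters and descendability*, arXiv:2612.10790.
- [Ha] W. Hara, *Dimension of the singularity category of a variety with rational singularities*, arXiv:1605.06891.
- [ILO] L. Illusie, Y. Laszlo, F. Orgogozo (eds.), *Travaux de Gabber sur l'uniformisation locale et la cohomologie étale des schémas quasi-excellents*, Astérisque 363–364 (2014).
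- [IT] S. B. Iyengar, R. Takahashi, *Annihilation of cohomology and strong generation of module categories*, Int. Math. Res. Not. (2016).
- [Li] J. Liu, *Annihilators and dimensions of the singularity category*, Nagoya Math. J. 250 (2023).
- [MMRS] L. Ma, P. M. McDonald, R. R.G., K. Schwede, *The Briançon–Skoda theorem for pseudo-rational and Du Bois singularities and uniformity in excellent rings*, arXiv:2510.11540.
- [Mi] Y. Mifune, *A lower bound for the Rouquier dimension of derived categories over commutative rings*, arXiv:2606.31246.
- [Ne] A. Neeman, *Strong generators in $\mathbf D^{\mathrm{perf}}(X)$ and $\mathbf D^b_{\mathrm{coh}}(X)$*, Ann. of Math. 193 (2021).
- [Ro] R. Rouquier, *Dimensions of triangulated categories*, J. K-Theory 1 (2008).
- [St] *The Stacks Project*, chapter "Differential Graded Sheaves".
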